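\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}{Claim}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\newcommand{\hz}{\hat z}
\newcommand{\hT}{\widehat T}
\newcommand{\hY}{\widehat Y}
\newcommand{\hmu}{\hat\mu}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\supp}{supp}

\title[Periodic optimization for non-uniformly hyperbolic maps]{On typically periodic optimization for non-uniformly hyperbolic maps}
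\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the probabilistic form of the typically periodic optimization conjecture, for functions of any finite smoothness, for all Collet-Eckmann S-unimodal maps and for a positive measure set of H\'enon maps. This is deduced from a theorem on hyperbolic maximizing measures of arbitrary $C^2$ maps. We also show that the conjecture fails for uncountably many tent maps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
For a continuous self-map $T$ of a compact metric space $X$ and a continuous function $\phi:X\to\R$, put
\[
\beta(\phi):=\max_\nu\int\phi\dif\nu ,
\]
where $\nu$ runs over the $T$-invariant Borel probability measures. A measure attaining the maximum is a {\bf maximizing measure} of $\phi$. Hunt and Ott \cite{HO96} predicted that when $T$ is chaotic and $\phi$ is a typical smooth function, the maximizing measure sits on a periodic orbit. This is the {\bf typically periodic optimization} ({\bf TPO}) conjecture. Its topological form, stated by Yuan and Hunt \cite{YH99}, asks for an open and dense set of functions. Its probabilistic form, which is closer to the original prediction, asks for a prevalent set. See \cite{Boc18,Jen19} for surveys.

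For uniformly expanding or hyperbolic systems, the topological form was proved for Lipschitz and $C^1$ functions by Contreras \cite{Con16} and by Huang et al.\ \cite{HLMXZ}. The probabilistic form has been studied on shift spaces by Bochi and Zhang \cite{BZ16}, by Ding, Li and Zhang \cite{DLZ24}, and by Hao, Koval and Li \cite{HKL26}. Gao, Shen and Zhang \cite{GSZ25} proved it for smooth functions over real analytic expanding circle maps.

Less is known without uniform hyperbolicity. Our starting point is the article \cite{GG24} of B.~Gao and R.~Gao. They proved the topological form, for Lipschitz functions, for piecewise expanding unimodal maps and for Collet-Eckmann S-unimodal maps. They needed an assumption on the $\omega$-limit set of the turning point, and left open whether it can be removed. The topological form is also known for expanding Thurston maps \cite{LZ25} and for many subshifts \cite{HJXZa}, while it fails for certain beta-shifts \cite{HJXZb}. Results in which the map is perturbed as well can be found in \cite{HHJL26}.

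In this article we treat the probabilistic form, for smooth functions, with no uniform hyperbolicity.

\subsection{Statement of results}
Let $M$ be a closed smooth manifold. We call $(X,T)$ a {\bf smooth system} if $X\subset M$ is compact, $T$ is a $C^2$ map from a neighborhood of $X$ to $M$, $TX\subset X$, and every periodic orbit lying close enough to $X$ is contained in $X$. The last condition holds if $X=M$, or if $TX$ lies in the interior of $X$. The map may be non-invertible and may have critical points. An ergodic measure is {\bf hyperbolic} if none of its Lyapunov exponents is zero; the exponent $-\infty$ is allowed.

For real $r>0$, $C^r(M)$ is the usual Banach space, a H\"older space if $r\notin\Z$. A property holds for {\bf prevalent} $\phi\in C^r(M)$ if there is a compactly supported Borel probability measure on $C^r(M)$ such that, for \emph{every} $\phi_0\in C^r(M)$, the function $\phi_0+g$ has the property for almost every $g$. Prevalent sets are dense \cite{HSY92}. Whatever we say about $C^1(M)$ also holds, with the same proof, for the space $Lip(M)$ of Lipschitz functions.

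\begin{thm}\label{thm:main}
Let $(X,T)$ be a smooth system and let $0<r<\infty$. A prevalent $\phi\in C^r(M)$ has a unique maximizing measure $\mu$, and if $\mu$ is hyperbolic then the following hold.
\begin{itemize}
\item[(1)] The support of $\mu$ is uniformly hyperbolic, and it can be covered by $O(n)$ balls of radius $e^{-n}$ as $n\to\infty$.
\item[(2)] The support of $\mu$ is a periodic orbit in each of the following cases:
\begin{itemize}
\item[(a)] $r<2$;
\item[(b)] $\dim M=1$;
\item[(c)] $\dim M=2$, $T$ is a diffeomorphism onto its image, and $\int\log|\det DT|\dif\mu\ne0$.
\end{itemize}
\end{itemize}
\end{thm}

\begin{rmk} A few comments are in order.
\begin{itemize}
\item Case (a) has no restriction on the dimension. For H\"older, Lipschitz and $C^1$ functions, a zero Lyapunov exponent is thus the only obstruction to the probabilistic TPO conjecture. Irrational rotations show that it is a real obstruction.
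\item Assertion (1) says that the support has at most linear complexity. This is a strong form of the low complexity expected in \cite{Boc18}.
\item For $r\ge2$, outside cases (b) and (c), we prove only (1). We do not know whether periodicity holds there.
\end{itemize}
\end{rmk}

In the classical examples of non-uniformly hyperbolic dynamics every ergodic measure is hyperbolic, and we obtain the conjecture itself. S-unimodal maps and the Collet-Eckmann condition are understood as in \cite{NS98,GG24}.

\begin{thm}\label{thm:examples}
Let $(X,T)$ be one of the following:
\begin{itemize}
\item an S-unimodal map satisfying the Collet-Eckmann condition;
\item the map $x\mapsto ax(1-x)$ on $[0,1]$, for Lebesgue a.e.\ $a\in(1,4]$;
\item a strongly regular H\'enon-like diffeomorphism in the sense of Berger \cite{Ber19}, with $X$ a compact set that is mapped into its interior.
\end{itemize}
Then for every $0<r<\infty$, a prevalent $C^r$ function is uniquely maximized by a periodic orbit. The same holds for an open and dense set of Lipschitz functions, and of $C^r$ functions for $r=2,3,\dots,\infty$.
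\end{thm}

The third class contains the H\'enon maps $(x,y)\mapsto(x^2+a+y,bx)$ for small $b\neq0$ and $a$ in a set of positive Lebesgue measure. In the first class nothing is assumed about the $\omega$-limit set of the turning point. For piecewise expanding maps, in contrast, the assumption made in \cite{GG24} cannot be removed.

\begin{thm}\label{thm:tent}
For uncountably many $a\in(\sqrt2,2)$, the tent map of slope $a$ admits a non-empty open set of Lipschitz functions none of which is maximized by a periodic orbit.
\end{thm}

\subsection{Comments on the proof}
The arguments in \cite{Con16,HLMXZ} need a sub-action, which may not exist in our setting. They also need perturbations as large as the error made by closing an orbit. This fails for smooth functions: closing a gap of size $\rho$ may cost $\rho$, whereas a $C^r$-small bump of width $\rho$ has height at most $\rho^r$.

For assertion (1) we use randomness only to get a weak stability property. If an invariant measure is maximizing up to an error $\Delta$, then it lies within distance $O(\Delta^\theta)$ of $\mu$, for some possibly tiny $\theta>0$. The main step, Proposition~\ref{prop:linear}, shows that this already forces linear complexity, whatever $\theta$ is. Two orbit segments with nearly the same endpoints can be exchanged at little cost, so by stability they visit nearly the same points. If there are no short periodic orbits nearby, they visit these points in the same order, and then they are exponentially close in the middle.For assertion (2) we show that an almost maximizing periodic orbit must nearly cross itself, so that it can be cut into one of half the length. If the cutting loses a factor less than $2$ in the logarithmic scale, then the periods grow faster than linearly, which contradicts (1).

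Several ingredients are borrowed. Lemma~\ref{lem:random} is in the spirit of the isolation lemma \cite{MVV87} and of \cite{BZ16,DLZ24}. Lemmas~\ref{lem:pesin} and~\ref{lem:livsic} are versions of Katok's closing lemma \cite{Kat80} and of the Liv\v{s}ic argument. That a path without repetitions is determined by the set of its vertices was exploited by Bressaud and Quas \cite{BQ07}. The cutting of periodic orbits comes from \cite{HLMXZ}. Transversality between inverse branches is used for expanding circle maps in \cite{GS24,GSZ25}, and Lemma~\ref{lem:cohom} goes back to Bousch \cite{Bou00}. Theorem~\ref{thm:tent} adapts to continuous maps the Sturmian mechanism found for beta-shifts in \cite{HJXZb}.

\subsection{Conventions and notations}
\begin{itemize}
\item We embed $M$ in some $\R^d$ and use the Euclidean distance $\dist$. The best Lipschitz constant of $f$ is $\lip(f)$. We fix $\ell\ge1$ with $\lip(T|_X)\le e^\ell$.
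\item We write $\cS_nf=\sum_{0\le k<n}f\circ T^k$ and $W(\nu,\nu')=\sup\{\int f\dif(\nu-\nu'):\lip(f)\le1\}$.
\item When $\phi$ is understood, $\Delta(\nu)=\beta(\phi)-\int\phi\dif\nu$ for invariant $\nu$. A periodic orbit $\cO$ is identified with its invariant measure in the expressions $\Delta(\cO)$ and $W(\cO,\nu)$.
\item For an invariant set $Y$, $\hY$ is the space of full orbits $\hx=(x_k)_{k\in\Z}$ in $Y$, and $\hT$ is the shift. The lift of an invariant measure $\mu$ is $\hmu$.
\item The letters $C,c$ denote positive constants that may change from line to line.
\end{itemize}

The tools are collected in \S~\ref{se:pre}. Theorems~\ref{thm:main} and~\ref{thm:examples} are proved in \S~\ref{se:proof}, and Theorem~\ref{thm:tent} in \S~\ref{se:tent}. The proof of Lemma~\ref{lem:pesin} is given in \S~\ref{app}.

\section{Preliminaries}\label{se:pre}

\subsection{On random perturbations}
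Fix a smooth $\psi\ge0$ on $\R^d$, supported in $(-1,1)^d$, whose integer translates sum to $1$. For $j\ge1$ and $i\in\Z^d$ put $\psi_{j,i}(x)=\psi(2^jx-i)$, keeping only the $O(2^{dj})$ indices for which the support meets $M$. At each point of $M$, and for each $j$, some $\psi_{j,i}$ is at least $2^{-d}$. Fix also smooth functions $f_k$ with $\|f_k\|_{C^r}\le2^{-k}$ whose span is dense in $C^2(M)$. Our random function is
\[
g=\sum_{j,i}a_j\,\omega_{j,i}\,\psi_{j,i}+\sum_k\omega_kf_k,\qquad a_j=j^{-3}2^{-rj}.
\]
All the coefficients are independent. Each $\omega_k$ is uniform on $[-1,1]$, and $\omega_{j,i}$ has a density $\varrho_j$ proportional to $e^{-|t|}$ on $[-dj,dj]$. The terms with a given $j$ add up to a function of $C^r$ norm $O(j^{-2})$. So the law of $g$ is compactly supported in $C^r(M)$.

\begin{lem}\label{lem:random}
Let $\phi_0$ be continuous and let $\theta=1/(3d+r+4)$. Almost surely $\phi=\phi_0+g$ has a unique maximizing measure $\mu$, and there are $C,c>0$ such that the following hold for every invariant $\nu$.
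\begin{itemize}
\item[(1)] $W(\nu,\mu)\le C\Delta(\nu)^\theta$.
\item[(2)] If $0<\rho<\frac12$, one of $\mu,\nu$ gives mass at least $\eta$ to a ball $B(x,\rho)$, and the other gives no mass to $B(x,C\rho)$, then $\Delta(\nu)\ge c\,\eta^3\rho^r|\log\rho|^{-5}$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $j$ and $h\in(0,1]$. Let $b_i(t)$ be $\beta(\phi)$ as a function of $t=\omega_{j,i}\in\R$, with the other coefficients frozen. It is convex, and where it is differentiable, $b_i'=a_j\int\psi_{j,i}\dif\mu$ for any maximizing $\mu$. Hence $0\le b_i'\le a_j$, and $\sum_ib_i'=a_j$ almost surely. Put $D_i=b_i(t+h)+b_i(t-h)-2b_i(t)\ge0$. Then
\[
\int D_i\,\varrho_j\dif t=\int_0^h\!\!\int b_i'(t)\big(\varrho_j(t-s)-\varrho_j(t+s)\big)\dif t\dif s .
\]
The bracket is at most $3s\varrho_j(t)$, except on an interval of length $2s$ where it is at most $Ce^{-dj}$. Summing over $i$ gives $\mathbb E\sum_iD_i\le Ch^2a_j$.

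Suppose that $\mu$ is maximizing, $\Delta(\nu)\le a_jh\eta/2$, and $|\int\psi_{j,i}\dif(\nu-\mu)|\ge\eta$ for some $i$. Testing $b_i(t+h)$ and $b_i(t-h)$ with $\nu$ and $\mu$, in the appropriate order, gives $D_i\ge a_jh\eta/2$. By Markov's inequality such measures exist with probability at most $Ch/\eta$. Take $\eta=2^{-k}$ and $h=\ve j^{-2}\eta^2$, sum over $j\geq1$ and $k\ge0$, and let $\ve\to0$. Almost surely there is $c>0$ such that
\[
\Delta(\nu)\ge c\,j^{-5}2^{-rj}\Big|\int\psi_{j,i}\dif(\nu-\mu)\Big|^3\qquad\text{for all }\nu,j,i .
\]
This gives uniqueness, and (2) follows by taking $2^{-j}$ comparable to $\rho$. Up to a constant, a $1$-Lipschitz function is within $C2^{-j}$ of a combination of the $\psi_{j,i}$ with bounded coefficients. So
\[
W(\nu,\mu)\le C2^{-j}+C2^{dj}\big(j^52^{rj}\Delta(\nu)\big)^{1/3},
\]
and (1) follows by taking $2^{-j}$ comparable to $\Delta(\nu)^\theta$.
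\end{proof}

\subsection{On hyperbolic measures}
Given $\hx\in\widehat X$, write $A_k=D_{x_k}T$. Consider projections $\Pi_k$ of $T_{x_k}M$ such that $A_k\Pi_k=\Pi_{k+1}A_k$ and $A_k$ maps $\ker\Pi_k$ bijectively onto $\ker\Pi_{k+1}$. Their Green function is
\[
G(k,j)=\begin{cases}A_{k-1}\cdots A_j\Pi_j,&k\ge j,\\ -(A_{j-1}\cdots A_k|_{\ker\Pi_k})^{-1}(I-\Pi_j),&k<j.\end{cases}
\]
If $v_{k+1}=A_kv_k+w_k$ for $i\le k<j$, then for $i\le k\le j$,
\begin{equation}\label{eq:voc}
v_k=G(k,i)v_i-G(k,j)v_j+\sum_{i<l\le j}G(k,l)w_{l-1},
\end{equation}
where for $k=j$ the second term is to be read as $+(I-\Pi_j)v_j$.

For $\chi>0$, $0\le\ve\le\chi/2$ and $H\ge1$, let $\Lambda(\chi,\ve,H)$ be the set of $\hx$ admitting such projections with
\[
\|G(k,j)\|\le He^{\ve|j|-\chi|k-j|}\qquad\text{for all }j,k\in\Z .
\]
A compact invariant set $Y$ is {\bf uniformly hyperbolic} if $\hY$ lies in some $\Lambda(\chi,0,H)$. If $\mu$ is hyperbolic, then there is $\chi>0$ such that $\hmu(\bigcup_H\Lambda(\chi,\ve,H))=1$ for every $\ve>0$. This is a consequence of the semi-invertible Oseledets theorem; see \cite{DF18} and \cite[Proposition~3.2]{BD19}.

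\begin{lem}\label{lem:pesin}
The set $\Lambda_0=\Lambda(\chi,\ve,H)$ is compact, and there are $N,C\ge1$ with the following properties.
\begin{itemize}
\item[(1)] If $\hx\in\Lambda_0$, $y\in X$ and $\dist(x_{k-m},T^ky)\le e^{-\ve m}/C$ for $0\le k\le2m$, then $\dist(x_0,T^my)\le e^{-\chi m/2}$.
\item[(2)] Let $\Lambda\subset\Lambda_0\cap\hT^{-N}\Lambda_0$. Let $\hx^i\in\Lambda$ and $n_i\ge N$, for $i\in\Z/q\Z$, satisfy $\hT^{n_i}\hx^i\in\Lambda$ and $\dist(x^i_{n_i},x^{i+1}_0)\le\rho\le1/C$. Then some point of $X$ fixed by $T^{\sum n_i}$ follows the segments $(x^i_k)_{0\le k<n_i}$ in turn, with error at most $C\rho e^{-\chi\min\{k,n_i-k\}/2}$ at $x^i_k$.
\end{itemize}
\end{lem}

We call a measurable set $\Lambda$ as in (2) a {\bf block}, and a list of segments as in (2) a {\bf $\rho$-cycle} in $\Lambda$. We say that the cycle {\bf closes} to the resulting periodic orbit. A time $t$ with $\hT^t\hx\in\Lambda$ is a {\bf visit} of $\hx$.

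\begin{lem}\label{lem:livsic}
Let $\phi$ be $\alpha$-H\"older, let $\mu$ be an ergodic maximizing measure with support $Y$, and let $\Lambda$ be a block with $\hmu(\Lambda)>0$.
\begin{itemize}
\item[(1)] After removing a null set from $\Lambda$, every $\rho$-cycle in $\Lambda$ with small $\rho$ closes to an orbit $\cO$ with $\Delta(\cO)\le C\rho^\alpha$.
\item[(2)] If $\Lambda=\hY$, then $\Delta(\nu)\le C\int\dist(\cdot,Y)^\alpha\dif\nu$ for every invariant $\nu$.
\end{itemize}
\end{lem}

\begin{proof}
Take a $\hmu$-typical $\hx\in\Lambda$ and put $u_t=\cS_t(\phi-\beta(\phi))(x_0)$. Atkinson's theorem \cite{Atk76} says that, for an integrable function of mean zero, almost every point of a measurable set returns to that set infinitely often with Birkhoff sum as small as we please. So for each visit $t\ge0$ there are arbitrarily large visits $t'$ with $\dist(x_t,x_{t'})$ and $|u_t-u_{t'}|$ arbitrarily small.

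Let $s,t\ge0$ be visits with $\rho=\dist(x_s,x_t)$ small. Close the segment from $s$ to $t'$. The sum of $\phi-\beta(\phi)$ over a periodic orbit is at most $0$, so in the limit $u_t-u_s\le C\rho^\alpha$. By symmetry $|u_t-u_s|\le C\rho^\alpha$. Thus $x_t\mapsto u_t$ extends to an $\alpha$-H\"older function $u$ on $M$. By continuity,
\[
\cS_n(\phi-\beta(\phi))(z_0)=u(z_n)-u(z_0)
\]
for every $\hz$ in the support of the restriction of $\hmu$ to $\Lambda\cap\hT^{-n}\Lambda$. Hence, once a null set is removed, the sum of $\phi-\beta(\phi)$ along a $\rho$-cycle of $q$ segments is at least $-Cq\rho^\alpha$. Closing changes this sum by at most $Cq\rho^\alpha$, which proves (1). If $\Lambda=\hY$, then the $\alpha$-H\"older function $\phi-\beta(\phi)-u\circ T+u$ vanishes on $Y$, which proves (2).
\end{proof}

\subsection{On a cohomological equation}

\begin{lem}\label{lem:cohom}
Let $S\subset\R$ be a finite union of disjoint closed intervals. Let $F:S\to\R$ be $C^1$ with $|F'|>1$, and injective outside a finite set. Then for each Lipschitz $f:\R\to\R$ there is $u:\R\to\R$ with $\lip(u)\le C\lip(f)$ such that $f-u\circ F+u$ is constant on each component of $S$. Here $C$ is independent of $f$.
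\end{lem}

\begin{proof}
Send $v\in L^\infty(\R)$ to the function equal to $((f'+v)/F')\circ F^{-1}$ on $F(S)$ and to $0$ elsewhere. This map is a contraction, and its fixed point satisfies $\|v\|_\infty\le C\lip(f)$. If $u$ is a primitive of the fixed point, then $(u\circ F)'=f'+u'$ a.e.\ on $S$.
\end{proof}

\section{Proof of the main results}\label{se:proof}

In \S\S~\ref{sse:linear}--\ref{sse:low} we fix $\phi_0\in C^r(M)$ and a function $\phi=\phi_0+g$ satisfying the conclusions of Lemma~\ref{lem:random}. It is H\"older with exponent $\alpha=\min\{r,1\}$. Its maximizing measure $\mu$ is ergodic, because it is unique. \emph{We assume that $\mu$ is hyperbolic and not periodic.}

\subsection{Establishing a linear bound}\label{sse:linear}
For real $n>0$, let $p(n)$ be the least period of a periodic orbit $\cO$ with $\Delta(\cO)\le e^{-n}$. It is finite by recurrence and Lemma~\ref{lem:livsic}, and it is non-decreasing. It tends to infinity, since otherwise a limit of such orbits would be a periodic maximizing orbit.

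\begin{prop}\label{prop:linear}
We have $p(n)=O(n)$ as $n\to\infty$.
\end{prop}

In this subsection and the next, blocks are taken with the null set of Lemma~\ref{lem:livsic} removed. Since $\mu$ has no atoms, we may also require that $\dist(x_0,x_k)$ be bounded below on the block for $1\le k<N$, at an arbitrarily small cost in measure. Then any sufficiently close return between two visits is a cycle.

Fix $K\ge\max\{3,6/\theta,4/\alpha\}$ and write $n_i=K^in$. For any block $\Lambda$ and all large $n$, Lemmas~\ref{lem:random} and~\ref{lem:livsic} give the following.
\begin{itemize}
\item[(F1)] If $\Delta(\cO)\le e^{-Kn}$, then $W(\cO,\mu)\le e^{-5n}$. Hence $\mu\{\dist(\cdot,\cO)>e^{-n}\}\le e^{-4n}$.
\item[(F2)] An $e^{-Kn/2}$-cycle closes to an orbit with $\Delta\le e^{-n}$. Hence, by Poincar\'e recurrence, if $E\subset\Lambda$ and $\{x_0:\hx\in E\}$ has diameter at most $e^{-Kn/2}$, then $p(n)\le1/\hmu(E)$.
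\end{itemize}
Choose an integer $J$ with $1.8^{J-1}\ge335K^5$, and put
\[
B=K^{5(J+1)},\qquad m=\lceil2KBn/\chi\rceil,\qquad\tau=2m,\qquad s=\lfloor n/(4K\ell)\rfloor .
\]
The multiples of $s$ in $[0,\tau]$ are called {\bf checkpoints}. Their number is at most a constant $b$. We now fix a block $\Lambda$ with $\ve=\chi/(16K^2B)$ and $\hmu(\Lambda)\ge1-\delta$, where $\delta=1/(100(b+1))$. Distances grow by at most a factor $e^{n/(4K)}$ between checkpoints, so Lemma~\ref{lem:pesin}(1) gives, for large $n$:
\begin{itemize}
\item[(F3)] If $\hT^m\hx\in\Lambda$ and $\dist(x_k,T^ky)\le2e^{-n/K}$ at every checkpoint $k$, then $\dist(x_m,T^my)\le e^{-KBn}$.
\end{itemize}

Take an orbit realizing $p(n_5)$, and divide its closed $e^{-n_4}$-neighborhood into $p(n_5)$ {\bf cells} by assigning each point to a nearest point of the orbit. Cells have diameter at most $2e^{-n_4}$, and by (F1) they carry all of $\mu$ except a mass $e^{-4n_4}$. Call an integer $q\in[1,p(n_5)]$ {\bf admissible} if it divides $k$ whenever $\hx,\hT^k\hx\in\Lambda$, the points $x_0$ and $x_k$ lie in the same cell, and $0<k\le\tau+301p(n_5)^2$. The integer $1$ is always admissible. In the claims below, $n$ is large.

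\begin{clm}\label{clm:exchange}
If $p(n)>\tau$ and $q$ is admissible, then $p(Bn)\le301\,p(n_5)^2/q$.
\end{clm}

\begin{proof}
Let $\cG$ be the set of $\hx$ with the following properties:
\begin{itemize}
\item $0$, $m$ and $\tau$ are visits, and $x_0$ and $x_\tau$ lie in cells;
\item among any $s$ consecutive times in $[0,2\tau]$, more than half are visits.
\end{itemize}
By the ergodic theorem, $\hmu(\cG)\ge0.95$. Divide $\cG$ into {\bf classes} according to the cells of $x_0$ and $x_\tau$. Choose a point in each class, and let $\hx^*$ denote the point chosen in the class of $\hx$.

{\bf Step 1.} For Lipschitz $f$, put $D_f(\hx)=\cS_\tau f(x_0^*)-\cS_\tau f(x_0)$ on $\cG$, and $D_f=0$ elsewhere. We show that
\begin{equation}\label{eq:exchange}
\int|D_f|\dif\hmu\le4\tau\lip(f)e^{-5n_2}.
\end{equation}
Take a typical $\hx\in\Lambda$ and a large visit $P$ with $\dist(x_0,x_P)\le e^{-n_4}$. Fix a residue $i$ modulo $\tau$. For each $t\in[\tau,P-2\tau]$ with $t\equiv i$ and $D_f(\hT^t\hx)>0$, replace the segment $x_t,\dots,x_{t+\tau-1}$ by the initial segment of $(\hT^t\hx)^*$. This turns $x_0,\dots,x_{P-1}$ into a $2e^{-n_4}$-cycle. By (F2) it closes to an orbit $\cO_i$ with $\Delta(\cO_i)\le e^{-n_3}$, and by (F1), $W(\cO_i,\mu)\le e^{-5n_2}$. The mean of $f$ over $\cO_i$ is
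\[
\frac1P\Big(\cS_Pf(x_0)+\sum_{t\equiv i}D_f^+(\hT^t\hx)\Big)+O\big(\lip(f)e^{-n_4}\big).
\]
Sum over $i$ and let $P\to\infty$. This gives $\int D_f^+\dif\hmu\le2\tau\lip(f)e^{-5n_2}$. Applying the same bound to $-f$ proves \eqref{eq:exchange}.

{\bf Step 2.} We show that, outside a subset of $\cG$ of measure $o(1)$,
\begin{equation}\label{eq:middle}
\dist(x_m,x_m^*)\le e^{-KBn}.
\end{equation}
Choose $j$ with $2^{-j}$ comparable to $e^{-n_2}$, and let $\rho=2\sqrt d\,2^{-j}$. Let $f=\sum_i\pm\psi_{j,i}$ with independent random signs, so that $\lip(f)\le Ce^{n_2}$. Suppose that some $x_k$ with $0\le k<\tau$ is at distance more than $\rho$ from all of $x_0^*,\dots,x^*_{\tau-1}$. Then $|D_{\psi_{j,i}}(\hx)|\ge2^{-d}$ for some $i$, so the average of $|D_f(\hx)|$ over the signs is at least $2^{-d}$. By \eqref{eq:exchange}, the set of such $\hx$ has measure at most $C\tau e^{-4n_2}$.

For every other $\hx\in\cG$, we check by induction that $\dist(x_k,x_k^*)\le\rho$ for $0\le k\le\tau$. This holds for $k=0$ and $k=\tau$. If it holds for $k-1$, where $k<\tau$, choose $l<\tau$ with $\dist(x_k,x_l^*)\le\rho$. Then $\dist(x_k^*,x_l^*)\le(1+e^\ell)\rho$. For some $0\le t<s$, both $k+t$ and $l+t$ are visits of $\hx^*$, and the corresponding points are within $e^{-Kn/2}$. If $l\ne k$, then (F2) gives $p(n)\le\tau$, contrary to the hypothesis. So $l=k$, which completes the induction. Now \eqref{eq:middle} follows from (F3).

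{\bf Step 3.} Write $p=p(n_5)$ and $P=q\lceil300p^2/q^2\rceil\le301p^2/q$. By averaging, there is $\hx$ such that, for at least $0.9P$ times $t\in[0,P)$, the point $\hT^t\hx$ belongs to $\cG$ and satisfies \eqref{eq:middle}.

For each residue $i$ modulo $q$, let $k_i$ be the number of cells that contain $x_t$ for some visit $t\in[0,P+\tau)$ with $t\equiv i$. Admissibility gives $\sum_ik_i\le p$. So fewer than $q/10$ residues have $k_i>10p/q$. Discard the times $t$ for which $t$ or $t+\tau$ has such a residue. At least $0.7P\ge210p^2/q$ times remain, and they give at most $q(10p/q)^2=100p^2/q$ classes. So two of them, $t<t'$, give the same class. Then $t+m$ and $t'+m$ are visits, and $\dist(x_{t+m},x_{t'+m})\le2e^{-KBn}$. By (F2), $p(Bn)\le P$.
\end{proof}

\begin{clm}\label{clm:subexp}
We have $\log p(n)=O(\sqrt n)$.
\end{clm}

\begin{proof}
If $p(n)>\tau$, then $p(Bn)\le301p(n_5)^2$ by Claim~\ref{clm:exchange}. Suppose instead that $p(n)\le\tau$, and let $\cO$ realize $p(n)$. By (F1), at least half of all $\hx$ satisfy $\hT^m\hx\in\Lambda$ and lie within $e^{-n/K}$ of $\cO$ at every checkpoint. Sort them by the nearest points of $\cO$ at the checkpoints. One of the resulting sets has measure at least $\tau^{-b}/2$. By (F3), we can apply (F2) to its image under $\hT^m$, and we get $p(Bn)\le2\tau^b$.

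Since $B\ge4K^5$, in both cases $\log p(4n_5)\le2\log p(n_5)+C\log n$. The claim follows by iteration.
\end{proof}

\begin{clm}\label{clm:divide}
There is an admissible $q\ge0.9\,p(n)$ that divides $p(n_5)$.
\end{clm}

\begin{proof}
Let $\cO$ realize $p=p(n_3)$. By Claim~\ref{clm:subexp}, $p\le e^n$. Join two points of $\cO$ if they are within $e^{-n_2}$, and call the connected components clusters. Let $q$ be $p$ divided by the greatest common divisor of the sizes of the clusters.

There are at most $q$ clusters. By (F1), the closed $e^{-n_2}$-neighborhood of one of them contains $x_0$ for a set of $\hx\in\Lambda$ of measure at least $0.9/q$. Its diameter is at most $3e^{n-n_2}$, so (F2) gives $p(n)\le q/0.9$.

Let $\cO'$ be any periodic orbit with $\Delta(\cO')\le e^{-n_3}$ and period $p'\le e^n$. We show that $q$ divides $p'$. By (F1), $W(\cO,\cO')\le2e^{-5n_2}$, so each point of $\cO'$ is within $2e^{n-5n_2}$ of $\cO$. For a cluster $Q$, consider $f=\max\{0,1-e^{n_2}\dist(\cdot,Q)\}$. Its mean over $\cO$ is $\#Q/p$, and its values on $\cO'$ are within $2e^{n-4n_2}$ of $0$ or $1$. So for some integer $k$,
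\[
|\#Q/p-k/p'|\le4e^{n-4n_2}<1/(pp').
\]
The two fractions are therefore equal. As $p'\#Q/p$ is an integer for every cluster, $q$ divides $p'$.

By (F2) and Claim~\ref{clm:subexp}, this applies to the orbits obtained by closing the returns in the definition of admissibility. It also applies to an orbit realizing $p(n_5)$.
\end{proof}

\begin{clm}\label{clm:grow}
We have $p(n_5)\ge1.8\,p(n)$.
\end{clm}

\begin{proof}
Suppose not. Then the integer $q$ of Claim~\ref{clm:divide} equals $p(n_5)$, which is the number of cells. For each cell, consider the set of $\hx\in\Lambda$ with $x_0$ in that cell. These $q$ sets have total measure at least $1-2\delta$. The first return time to each of them is either $q$ or at least $2q$, and by Kac's lemma its integral over that set is at most $1$. Hence the points with return time $q$ have total measure at least $1-4\delta$. In particular
\[
E=\{\hx\in\Lambda:\ \hT^q\hx\in\Lambda,\ \dist(x_0,x_q)\le2e^{-n_4}\}
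\]
has measure at least $1-4\delta$. By the choice of $\delta$, some $\hx$ lies in $E$ at every checkpoint and at time $m$. Then (F3) gives $\dist(x_m,x_{m+q})\le e^{-KBn}$, and (F2) gives $p(Bn)\le q$.

It follows that $p(4n_5)=p(n_5)<1.8\,p(4n)$. So the claim also fails for $4n$, and by induction $p$ is bounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Choose $A$ with $\tau\le An$ for large $n$, and put $R(n)=p(n_5)/p(n)$. By Claim~\ref{clm:grow}, $R\ge1.8$. Suppose that $p(n)>An$ for some large $n$. Claims~\ref{clm:exchange} and~\ref{clm:divide} give
\[
1.8^{J-1}R(n_5)\le\prod_{i=1}^JR(K^{5i}n)=\frac{p(Bn)}{p(n_5)}\le335\,R(n).
\]
Hence $R(n)\ge K^5R(n_5)$. In particular $R(n)\ge K^5$, so $p(n_5)>An_5$ and the argument can be repeated with $n_5$ in place of $n$. Thus $R(K^{5i}n)\to0$ as $i\to\infty$, which is impossible.
\end{proof}

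\subsection{Proof of Theorem~\ref{thm:main}~(1)}
Assertion (1) is trivial for a hyperbolic periodic orbit. Under our standing assumption it is contained in the following. Put $Y=\supp\mu$.

\begin{prop}\label{prop:support}
For large $n$, the set $Y$ is within Hausdorff distance $e^{-n}$ of a periodic orbit of period $O(n)$, and
\begin{equation}\label{eq:mass}
\mu(B(y,e^{-n}))\ge c/n\qquad\text{for all }y\in Y .
\end{equation}
Moreover, $Y$ is uniformly hyperbolic.
\end{prop}

\begin{proof}
For integers $n$, let $\cO_n$ realize $p(Kn)$. It has $O(n)$ points, and $W(\cO_n,\mu)\le e^{-5n}$. Testing with the distance functions to $\cO_n$ and $\cO_{n+1}$ shows that these orbits are within Hausdorff distance $e^{-4n}$ of each other. So $\cO_n$ is within $e^{-3n}$ of a limit set $Y'\supset Y$. For $y\in Y'$, testing with $\max\{0,1-e^n\dist(\cdot,y)\}$ gives \eqref{eq:mass}. Hence $Y'=Y$.

Now take a block $\Lambda\subset\Lambda(\chi,\ve,H)$ of measure at least $0.9$, with $\ve$ to be chosen. Apply (F1) to an orbit realizing $p(n_3)$. By recurrence we find $\hx\in\Lambda$ and a visit $0<P\le2p(n_3)$ with $\dist(x_0,x_P)\le2e^{-n_2}$. This segment closes to an orbit $\cO$ with $W(\cO,\mu)\le e^{-5n}$. By \eqref{eq:mass}, every $y\in Y$ is within $3e^{-n}$ of some $x_t$ with $0\le t\le P$.

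Put $l=\lfloor n/(4\ell)\rfloor$. For $0\le k\le2l$, the derivatives of $T$ at $T^ky$ and at $x_{t+k}$ differ by $O(e^{-n/2})$, after identifying tangent spaces by parallel transport. Suppose that $v_{k+1}=D_{T^ky}T\,v_k+w_k$ for $0\le k<2l$. We regard the difference of the derivatives as part of the inhomogeneous term, and apply \eqref{eq:voc} along $\hx$:
\[
|v_l|\le CHe^{\ve(P+2l)}\Big((e^{-\chi l}+e^{-n/2})\max_k|v_k|+\max_k|w_k|\Big).
\]
We have $P+2l=O(n)$ with a constant independent of $\ve$. So we may choose $\ve$ small, and then fix $n$ large, to obtain
\begin{equation}\label{eq:apriori}
|v_l|\le\tfrac12\max_k|v_k|+C_1\max_k|w_k|
\end{equation}
along every orbit segment of length $2l$ in $Y$.

Almost every $\hz\in\hY$ has a Green function $G$. For a unit vector $w$, the sequence $v_k=G(k,j)w$ is bounded and solves the linearized equation, except for a jump $w$ at time $j$. By \eqref{eq:apriori}, $\sup_k|v_k|\le2C_1$. Applying \eqref{eq:apriori} repeatedly away from $j$ gives $|v_k|\le C2^{-|k-j|/l}$. So almost every $\hz$ lies in one compact set $\Lambda(\chi',0,H')$, and this set contains $\supp\hmu=\hY$.
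\end{proof}

In particular $\hY$ is a block, so Lemma~\ref{lem:livsic}(2) applies:
\begin{equation}\label{eq:near}
\Delta(\nu)\le C\int\dist(\cdot,Y)^\alpha\dif\nu\qquad\text{for every invariant }\nu .
\end{equation}
Hence $\mu$ is the only invariant measure on $Y$. So $Y$ is minimal and contains no periodic point. It is totally disconnected, because it has box dimension zero.

\subsection{Proof of Theorem~\ref{thm:main}~(2) in case (a)}
Since $r<2$, we can fix $\frac12<\gamma'<\gamma<\alpha/r$. Let $n$ be large, let $\cO$ realize $p(n)$, and put $\rho=e^{-\gamma n/\alpha}$. Each point of $\cO$ has mass at least $c/n$, and $\rho^re^n$ grows exponentially with $n$. So Lemma~\ref{lem:random}(2) and \eqref{eq:mass} show that $\cO$ and $Y$ are within Hausdorff distance $\rho$.

There are two points of $Y$ whose distance lies in $(2\rho,2e^\ell\rho]$. Otherwise the relation $\dist\le2\rho$ on $Y$ would be preserved by $T$. By recurrence we would get $k\ge1$ and $\hz\in\hY$ with $\dist(z_i,z_{i+k})\le2\rho$ for all $i\in\Z$. Then Lemma~\ref{lem:pesin}(1) with $\ve=0$ would make $z_0$ periodic.

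Consequently two distinct points of $\cO$ are within $C\rho$ of each other. They cut $\cO$ into two arcs, one of which has length at most $p(n)/2$. Replace the points of this arc by nearest points of $Y$. We obtain a periodic $C\rho$-pseudo-orbit in $Y$, whose length is at least $N$ because $Y$ has no periodic points. Grouping its steps into segments of length between $N$ and $2N$ gives a $C\rho$-cycle in $\hY$. This cycle closes to an orbit within $C\rho$ of $Y$, and by \eqref{eq:near} that orbit has $\Delta\le Ce^{-\gamma n}$. Hence
\[
p(\gamma'n)\le p(n)/2\qquad\text{for all large }n .
\]
It follows that $p(n)\ge cn^\sigma$ with $\sigma=\log2/\log(1/\gamma')>1$. This contradicts Proposition~\ref{prop:linear}. \qed

\subsection{Proof of Theorem~\ref{thm:main}~(2) in cases (b) and (c)}\label{sse:low}
We may assume $r\ge2$. A uniformly contracting minimal set is a periodic orbit, so $Y$ is expanding in case (b) and of saddle type in case (c). In case (c) we assume $\int\log|\det DT|\dif\mu<0$; otherwise we argue with $T^{-1}$. By unique ergodicity, some iterate of $T$ then contracts area near $Y$.

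We recall some standard facts. A totally disconnected minimal hyperbolic set is contained, within any given neighborhood, in a totally disconnected, transitive, locally maximal hyperbolic set $\Gamma$; see \cite[Chapter~4]{PU10} in case (b) and \cite{Ano10} in case (c). Periodic points are dense in $\Gamma$, so $\Gamma\subset X$. A Markov partition into small clopen sets identifies $\widehat\Gamma$ with a two-sided subshift of finite type. Further, there are a Lipschitz map $\pi:\Gamma\to\R$ and a $C^1$ map $F$ near $\pi(\Gamma)$, with $|F'|>1$ and $\pi\circ T=F\circ\pi$, such that $\pi$ identifies exactly the points with the same forward itinerary.

In case (b), $\pi$ is a change of coordinate. In case (c), it is the projection along local stable leaves onto finitely many unstable arcs. It is $C^1$ along unstable leaves, with non-zero H\"older derivative, and both laminations are tangent to $C^1$ line fields defined near $\Gamma$; see \cite[Appendix~1]{PT93} and \cite{PR02}. In case (c) we choose $\Gamma$ so close to $Y$ that $|\det DT^k|$ decays exponentially on $\Gamma$.

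We write $\pi\hx=\pi(x_0)$. Suppose that $\hy,\hy'\in\widehat\Gamma$ have the same symbol at time $0$. Let $\hz$ have the past of $\hy$ and the future of $\hy'$, and let $\hz'$ have the past of $\hy'$ and the future of $\hy$. Define
\[
\mathcal R_f(\hy,\hy')=\sum_{k\in\Z}\big(f(y_k)+f(y_k')-f(z_k)-f(z_k')\big).
\]
Coboundaries do not contribute to this sum. On $\widehat\Gamma$, the function $\phi-\beta(\phi)$ is cohomologous to a continuous non-positive function (see \cite{Jen19}), which must vanish on $\hY$. Therefore
\begin{equation}\label{eq:monotone}
\mathcal R_\phi(\hy,\hy')\ge0\qquad\text{for }\hy,\hy'\in\hY .
\end{equation}
Let $v(\hx)$ be the unstable vector at $x_0$ on which the derivative of $\pi$ equals $1$. Let $v_k$ and $v_k'$ be the orbits of $v(\hx)$ and $v(\hx')$ under $DT$, along $\hx$ and $\hx'$ respectively. For $\pi\hx=\pi\hx'$ and $f\in C^2(M)$, put
\[
\kappa_f(\hx,\hx')=\sum_{k\in\Z}\big(Df(v_k)-Df(v_k')\big).
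\]

\begin{lem}\label{lem:kappa}
The series converges. The function $\kappa_f$ is H\"older in the symbolic metric, and depends linearly and continuously on $f\in C^2(M)$. Moreover:
\begin{itemize}
\item[(1)] $\mathcal R_f(\hy,\hy')=(\kappa_f(\hx,\hx')+o(1))(\pi\hy-\pi\hy')$ as $(\hy,\hy')\to(\hx,\hx')$.
\item[(2)] If $\hx\ne\hx'$ lie in a compact invariant set without periodic points, then $\kappa_f(\hx,\hx')\ne0$ for some $f$.
\end{itemize}
\end{lem}

\begin{proof}
Put $t=\pi\hy-\pi\hy'$. The $k$-th term of $\mathcal R_f$, divided by $t$, tends to the $k$-th term of $\kappa_f$. We show that it is at most $C\|f\|_{C^2}e^{-c|k|}$ in absolute value. This gives convergence, continuity in $f$, and (1). It also gives the H\"older property, since the $k$-th term of $\kappa_f$ is H\"older with a constant at most exponential in $|k|$.

For $k<0$ the bound follows from backward contraction along unstable leaves. For $k\ge0$ the terms vanish in case (b). In case (c), let $k_0$ be the time up to which the forward itineraries of $\hy$ and $\hy'$ agree. For $0\le k\le k_0$, the four points are the corners of a quadrilateral made of leaves, with stable sides of order $s_k$ and unstable sides of order $u_k$. As the line fields are $C^1$, it differs from a parallelogram by $O(s_ku_k)$. So the $k$-th term of $\mathcal R_f$ is $O(\|f\|_{C^2}s_ku_k)$, and bounded distortion gives
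\[
s_ku_k\le C|t|\,|\det D_{y_0}T^k|\le C|t|e^{-ck}.
\]
For $k>k_0$, stable contraction bounds the term by $C\|f\|_{C^2}s_{k_0}e^{-c(k-k_0)}$. Since $u_{k_0}\ge c$, we have $s_{k_0}\le C|t|e^{-ck_0}$, and the bound follows.

For (2), let $-i$ be the last time at which the itineraries of $\hx$ and $\hx'$ differ. In case (b), $\kappa_f$ is the integral of $f'$ against a finite atomic signed measure. This measure has an atom at $x_{-i}$, because that point occurs nowhere else in the two backward orbits. So $\kappa_f\neq0$ for some $f$.

In case (c), put $d_k=(F^k)'(\pi\hx)$, and fix a smooth $h$ with $Dh(v(\cdot))\ge1$ on $\Gamma$. For large $L$, let $Q\subset\Gamma$ be the cylinder of points having the same symbols as $x_L$ at times $-L-i,\dots,0$. Take a smooth $f$ equal to $h$ near $Q$ and to $0$ near $\Gamma\setminus Q$. The terms of $\kappa_f$ with $k<0$, and those with both or neither of $x_k,x_k'$ in $Q$, contribute $O(1)$ uniformly in $L$. This covers all $k>L$. The term $k=L$ has absolute value at least $|d_L|$.

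Given $L_0$, neither $x_k$ nor $x_k'$ lies in $Q$ for $L-L_0<k<L$ once $L$ is large. Indeed, otherwise the itinerary of $\hx$ on $[0,L]$ would have a period less than $L_0$, and letting $L\to\infty$ would produce a periodic point. Thus
\[
|\kappa_f(\hx,\hx')|\ge|d_L|-C\sum_{0\le k\le L-L_0}|d_k|-C .
\]
This is positive for large $L_0$ and $L$, because $|d_{k+1}/d_k|\ge\min|F'|>1$.
\end{proof}

We now discard one more null set of functions $g$.

\begin{lem}\label{lem:transversal}
Almost surely, $\kappa_\phi(\hx,\hx')\ne0$ for all distinct $\hx,\hx'\in\hY$ with $\pi\hx=\pi\hx'$.
\end{lem}

\begin{proof}
The set $Y$ depends on $g$, so we treat all candidates at once. There are only countably many locally maximal sets, as each is the maximal invariant set of a finite union of balls from a countable basis. So we may fix $\Gamma$, together with its coding and $\pi$.

For an integer $A$, let $\Sigma_A\subset\widehat\Gamma$ consist of the sequences containing at most $Ak$ distinct words of length $k$, for every $k$. By Proposition~\ref{prop:support}, $\hY$ lies in some $\Sigma_A$. For fixed $k$, a word of length $n$ occurring in $\Sigma_A$ is specified by a list of at most $Ak$ words of length $k$ and by $\lceil n/k\rceil$ choices from that list. Hence the number of such words is $e^{o(n)}$, and $\Sigma_A$ has box dimension zero.

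Fix $k$ and write $\phi=\phi_1+\omega_kf_k$, where $\phi_1$ is independent of $\omega_k$. If $\kappa_\phi=0\ne\kappa_{f_k}$ at a pair in $\Sigma_A\times\Sigma_A$, then $\omega_k=-\kappa_{\phi_1}/\kappa_{f_k}$ at that pair. For given $\phi_1$, these values form a countable union of H\"older images of sets of dimension zero, hence a Lebesgue null set. So almost surely this happens for no $A$ and no $k$. Finally, by Lemma~\ref{lem:kappa}(2), at each pair in the statement some $\kappa_{f_k}$ is non-zero.
\end{proof}

Put $Z=\pi(Y)$. It is a minimal Cantor set for $F$.

\begin{lem}\label{lem:injective}
There is a finite union $S\supset Z$ of disjoint closed intervals on which $F$ is injective outside a finite set.
\end{lem}

\begin{proof}
Let $z\in Z$, and let $\hx\ne\hx'$ lie in the fiber of $\pi:\hY\to Z$ over $z$. By Lemma~\ref{lem:transversal} we may order them so that $\kappa_\phi(\hx,\hx')>0$. By \eqref{eq:monotone} and Lemma~\ref{lem:kappa}(1), we have $\pi\ge z$ on a neighborhood of $\hx$ in $\hY$, and $\pi\le z$ on a neighborhood of $\hx'$. If the fiber had three points, one of them would satisfy both inequalities. Then $\pi$ would be constant on an open subset of $\hY$, which is impossible because $\pi_*\mu$ has no atoms.

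So the fiber has one or two points. In either case, the fibers over points of $Z$ that approach $z$ strictly from one side converge to a single point. Hence on each side of $z$, the points of $Z\setminus\{z\}$ near $z$ have only one preimage in $Z$, given by one local inverse branch of $F$.

By compactness and total disconnectedness, we can cover $Z$ by finitely many closed intervals $I$ with disjoint interiors, each equipped with an inverse branch $\sigma_I$ of $F$, such that every interior point of $I$ in $Z$ has its only preimage in $Z$ given by $\sigma_I$. Put $S=\bigcup_I\sigma_I(I)$. This closed set contains all but finitely many points of $Z$, and hence all of $Z$.
\end{proof}

\begin{proof}[End of the proof]
Let $P(n)$ be the least period of a periodic orbit in $\Gamma$ whose image under $\pi$ lies in the $e^{-n}$-neighborhood of $Z$. Let $\cO_n$ be such an orbit. By Proposition~\ref{prop:support} and local maximality, $P(n)=O(n)$. All words of length $cn$ in the itinerary of $\cO_n$ occur in $Y$, so $\cO_n$ lies within $e^{-cn}$ of $Y$. By \eqref{eq:near} and Lemma~\ref{lem:random}(1), $W(\cO_n,\mu)\le e^{-cn}$ for large $n$.

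Fix disjoint neighborhoods of the components of $S$. The mass that $\pi(\cO_n)$ gives to one of them is a fraction with denominator $O(n)$, and it is exponentially close to the mass given by $\pi_*\mu$. So the fractions for $n$ and $n+1$ coincide when $n$ is large. Hence they are \emph{equal} to the mass given by $\pi_*\mu$.

Let $f:\R\to\R$ be $1$-Lipschitz, and let $u$ be given by Lemma~\ref{lem:cohom}. Near $S$, the function $f-u\circ F+u$ is the sum of a locally constant function and a $C$-Lipschitz function vanishing on $S$. The first summand has the same integral for $\pi(\cO_n)$ and for $\pi_*\mu$. It follows that
\[
W(\pi(\cO_n),\pi_*\mu)\le Ce^{-n}.
\]
By \eqref{eq:mass}, every point of $Z$ is then within $\rho=Cne^{-n}$ of $\pi(\cO_n)$.

Iterating a very close pair of points under $F$, we find two points of $Z$ whose distance lies in $(2\rho,C\rho]$. So two distinct points of $\pi(\cO_n)$ are within $C\rho$ of each other. Closing the shorter of the two arcs between them gives a periodic orbit in $\Gamma$, of period at most $P(n)/2$, whose image lies within $C\rho$ of $Z$. Therefore $P(\lfloor0.9n\rfloor)\le P(n)/2$ for all large $n$. This contradicts $P(n)=O(n)$, and completes the proof of Theorem~\ref{thm:main}.
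\end{proof}

\subsection{Proof of Theorem~\ref{thm:examples}}
Extend the interval maps to a neighborhood of the interval, viewed inside a circle. The boundary fixed point is repelling, so we obtain smooth systems. In the H\'enon case, view a neighborhood of $X$ inside the sphere.

In each case all ergodic measures are hyperbolic. For Collet-Eckmann S-unimodal maps they have positive exponent \cite{NS98,BK98}. By Avila and Moreira \cite{AM05}, almost every quadratic map either satisfies the Collet-Eckmann condition or has an attracting periodic orbit, and in the latter case the complement of the basin is uniformly expanding. For strongly regular H\'enon-like diffeomorphisms, every ergodic measure has a positive exponent \cite{Ber19}, and the other exponent is negative because area is contracted. So the statement on prevalence follows from cases (b) and (c) of Theorem~\ref{thm:main}.

In particular, functions maximized by a periodic orbit are dense. In the Lipschitz class, each of them is a limit of functions near which that orbit is the unique maximizer \cite[Lemma~2.2]{GG24}. This gives an open and dense set.

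For $r\ge2$, let $\phi$ be maximized by $\cO$, of period $p$. Fix a smooth $w\ge\dist(\cdot,\cO)^2$ that vanishes on $\cO$. Since $1$ is not an eigenvalue of $DT^p$ on $\cO$, for each $h\in C^2$ we can find a constant $b$ and a smooth $u$, depending linearly on the $1$-jet of $h$ along $\cO$, such that $h-b-u\circ T+u$ vanishes to first order on $\cO$. This function is bounded in absolute value by $C\|h\|_{C^2}w$ on $X$. So $\phi-\ve w+h$ is uniquely maximized by $\cO$ whenever $C\|h\|_{C^2}<\ve$. This gives an open and dense subset of $C^r$ for finite $r$. It also gives one of $C^\infty$, because smooth functions are dense in $C^r$ for each integer $r$. \qed

\section{On tent maps}\label{se:tent}

This section is devoted to the proof of Theorem~\ref{thm:tent}. We write the tent map as $T(x)=1-a|x|$ on $X=[-\frac1{a-1},\frac1{a-1}]$, where $\sqrt2<a<2$. Every ergodic measure is either the Dirac mass at the left endpoint or is carried by $[1-a,1]$. Put
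\[
z=\frac1{1+a},\qquad s=\frac{2(1-a)}{a^2},\qquad t=\frac{2-a}a,\qquad w=1+a-a^2 .
\]
Then $1-a<s<-z<0<t<z<a-1$. The intervals
\[
I_1=[1-a,s],\qquad I_2=[0,t],\qquad I_3=[a-1,1]
\]
are mapped by $T$ onto $[w,t]$, $I_3$ and $[1-a,w]$, respectively. So Lemma~\ref{lem:cohom} applies to $T$ on $S=I_1\cup I_2\cup I_3$.

Let $L=t+a-1$. Define a continuous non-decreasing map $G:\R\to\R$ by $G(x+L)=G(x)+L$ and
\[
G=T\ \text{ on }I_1,\qquad G=t\ \text{ on }[s,0],\qquad G=T^2+L\ \text{ on }I_2 .
\]
It lifts a monotone map of the circle $\R/L\Z$. Its rotation number $\varrho\in[0,1]$ is defined and continuous for $a\in[\sqrt2,2]$. It equals $1$ at $a=\sqrt2$, where $G(t)=t+L$, and $0$ at $a=2$, where $G(-1)=-1$. So $\varrho$ is irrational for uncountably many $a$. We fix such a slope.

The circle map has no periodic points, so $S$ contains no periodic orbit of $T$. An invariant measure of the circle map has no atoms. Hence it gives no mass to $[s,0]$, and it gives mass $\varrho$ to $I_2$. It induces a $T$-invariant probability measure $\mu$ on $S$ with $\mu(I_3)=\varrho/(1+\varrho)$.

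Fix a Lipschitz $h:X\to[0,1]$ that equals $0$ on $[1-a,t]$, and equals $1$ on $[z,1]$ and at the left endpoint of $X$.

\begin{lem}\label{lem:extremal}
Every invariant measure $\nu$ satisfies $\int h\dif\nu\ge\int h\dif\mu=\varrho/(1+\varrho)$.
\end{lem}

\begin{proof}
We may assume that $\nu$ is ergodic and carried by $[1-a,1]$. Define a self-map $F$ of $[1-a,z]$ by $F=T$ on $[1-a,-z]$ and $F=T^2$ on $(-z,z]$. With $\bar x=\min\{x,t\}$, we have
\[
G(\bar x)\le\overline{Fx}+L\cdot\mathbf 1_{(-z,z]}(x).
\]
Indeed, equality holds on $[1-a,-z]$ and on $I_2$. On $(-z,0]$ the left side is $t=1-a+L$. On $[t,z]$ the left side is constant and $F$ is increasing.

Since $G$ is monotone, iterating this inequality shows that every $F$-orbit visits $(-z,z]$ with lower frequency at least $\varrho$. Each such visit takes two steps of $T$, one of which lies in $[z,1]$, while every other step of $F$ is a single step of $T$. So $\nu([z,1])\ge\varrho/(1+\varrho)$.
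\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tent}]
Let $\phi=-h-\dist(\cdot,S)$, and let $f$ be Lipschitz. On $S$, the functions $h\circ T$ and $h$ are the indicators of $I_2$ and $I_3$. So by Lemma~\ref{lem:cohom},
\[
f=u\circ T-u+c_1+c_2\,h\circ T+c_3\,h\qquad\text{on }S,
\]
where $\lip(u)$, $|c_2|$ and $|c_3|$ are at most $C\lip(f)$. On $X$, the two sides differ by at most $C\lip(f)\dist(\cdot,S)$. If $\lip(f)$ is small enough, Lemma~\ref{lem:extremal} gives, for every invariant $\nu$,
\[
\int(\phi+f)\dif(\nu-\mu)\le-\frac12\int h\dif(\nu-\mu)-\frac12\int\dist(\cdot,S)\dif\nu\le-\frac12\int\dist(\cdot,S)\dif\nu .
\]
So every maximizing measure of $\phi+f$ is carried by $S$, which contains no periodic orbit.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:pesin}}\label{app}

The conditions defining $\Lambda_0$ pass to limits, so $\Lambda_0$ is compact. The image of $\Pi_j$ consists of the vectors with bounded forward orbit, and its kernel of the vectors admitting a bounded backward orbit. So the projections are unique, and $\Pi_0$ is continuous on $\Lambda_0$. In exponential charts along $\hx$, a nearby orbit satisfies
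\[
v_{k+1}=A_kv_k+E_k(v_k),
\]
where $E_k(0)=0$ and $E_k$ is $Ct$-Lipschitz on the ball of radius $t$.

{\bf Proof of (1).} Suppose that $|v_k|\le\rho$ for $|k|\le m$, and put $\|v\|=\max_ke^{\chi(m-|k|)/2}|v_k|$. Formula \eqref{eq:voc} on $[-m,m]$ gives $\|v\|\le Ce^{\ve m}(\rho+\rho\|v\|)$. If $\rho e^{\ve m}$ is small enough, then $\|v\|\le1$. This is the required bound on $v_0$.

{\bf Proof of (2).} First consider one segment, with $\hx,\hT^n\hx\in\Lambda_0$, and put $e(k)=\min\{k,n-k\}$. By uniqueness of the projections,
\[
\|G(k,j)\|\le He^{\ve e(j)-\chi|k-j|}\qquad\text{for }0\le j\le n .
\]
Prescribe small vectors $\xi=\Pi_0v_0$ and $\zeta=(I-\Pi_n)v_n$. Regard \eqref{eq:voc}, with $w_k=E_k(v_k)$, as a fixed point equation in the norm $\|v\|=\max_ke^{\chi e(k)/2}|v_k|$. Since $\ve\le\chi/2$, its non-linear part is $Ct$-Lipschitz on the ball of radius $t$, with $C$ independent of $n$. So there is an orbit segment $v$, depending continuously on $(\xi,\zeta)$, with $\|v\|\le C(|\xi|+|\zeta|)$ and
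\[
|v_0-\xi|+|v_n-\zeta|\le C\big(e^{-\chi n}+|\xi|+|\zeta|\big)(|\xi|+|\zeta|).
\]

Next consider a cyclic list of long segments with endpoints in $\Lambda_0$. Suppose that $\dist(x^i_{n_i},x^{i+1}_0)\le\rho$, and that $\hT^{n_i}\hx^i$ and $\hx^{i+1}$ are close in $\widehat X$. Apply the construction above to each segment, with data $(\xi_i,\zeta_i)$ of size at most $C'\rho$. The pieces fit together exactly when
\[
\xi_{i+1}-P_i\zeta_i=b_i+o(C'\rho)\qquad\text{for all }i .
\]
Here $P_i$ is parallel transport and $|b_i|\le C\rho$. The error term depends continuously on the data, and is uniformly $o(C'\rho)$ as $\min n_i\to\infty$ and $\rho\to0$. By continuity of $\Pi_0$, the linear map $(\xi_{i+1},\zeta_i)\mapsto\xi_{i+1}-P_i\zeta_i$ has a uniformly bounded inverse. For a suitable constant $C'$, Brouwer's theorem gives a solution. We obtain a periodic orbit with the stated estimate. It lies close to $X$, and hence in $X$.

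Finally, choose $N$ so large that the previous paragraph applies whenever $\rho$ is small, all $n_i\ge N$, and the two orbits at each junction are within $1/N$ of each other during the last $N$ steps. Given a $\rho$-cycle in a block, move every junction $N$ steps forward. The new endpoints lie in $\Lambda_0$, and during the last $N$ steps the two orbits at each junction are within $e^{\ell N}\rho$. So the previous paragraph applies for small $\rho$. Moving the junctions back changes only the constant $C$. \qed

\end{document}
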